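\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbf T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\tK}{\mathsf t}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A positive minimal control time for the Schr\"odinger equation\\ on compact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

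\begin{abstract}
We ask whether the Schr\"odinger equation on a compact Riemannian manifold, if exactly controllable from an open set in some time, must be so in every time. We prove that the answer is negative in every dimension $d\ge3$. Each compact manifold of such a dimension carries a smooth metric and a control region with any prescribed minimal time $T_0>0$. On the torus the metric can be analytic and arbitrarily close to the flat one, and the control region can have arbitrarily small measure. The proof views the Fourier modes along a family of closed geodesics as a singularly perturbed family of control systems. Its limit is a transport equation of finite speed, which determines $T_0$ and the asymptotics of the optimal times under a bound on the control.
\end{abstract}

\noindent{\bf Key words.} Schr\"odinger equation, minimal time, time optimal control, norm optimal control, observability, magnetic Laplacian

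\smallskip
\noindent{\bf AMS subject classifications.} 93B05, 93B07, 35Q41, 49J30, 58J47

\section{Introduction}

This paper is about the time needed to control the Schr\"odinger equation. To state the problem, let $\M$ be a compact connected smooth Riemannian manifold of dimension $d$. Let $\Delta$ be its Laplace--Beltrami operator, with the Dirichlet condition if $\partial\M\ne\emptyset$, and put $X=L^2(\M;\mathbb C)$ and $S_t={\rm e}^{it\Delta}$. Given a nonempty open set $\omega\subset\M$, consider
\begin{equation}\label{sys}
\dot y(t)=i\Delta y(t)+1_\omega u(t)\qquad(t\ge0),\qquad y(0)=\psi\in X.
\end{equation}
The system is \emph{exactly controllable in time $\tau$} if every $\psi$ can be steered to $y(\tau)=0$ by some $u\in L^2((0,\tau);X)$. By duality (see \cite{TW}), this holds if and only if there is $C>0$ with
\begin{equation}\label{obs}
\|\eta\|^2\le C\int_0^\tau\|1_\omega S_t\eta\|^2\dd t\qquad(\eta\in X).
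\end{equation}
For $M>0$ we also consider the time optimal control problem
$$
(TP)^M\qquad \tau^*(M,\psi):=\inf\{\tau>0\ |\ y(\tau)=0\ \text{for some $u$ with}\ \|u\|_{L^\infty((0,\tau);X)}\le M\}.
$$

The speed of propagation in \eqref{sys} is infinite, and the classical geometric results give \eqref{obs} for every $\tau>0$. This is so under the geometric control condition (Lebeau \cite{Leb}). It is also so for any open set of a flat torus (Jaffard \cite{Jaf}, Komornik \cite{Kom}, Anantharaman and Maci\`a \cite{AM}), for open subsets of the disk touching the boundary (Anantharaman, L\'eautaud and Maci\`a \cite{ALM}), and for any open set of a negatively curved closed surface (Dyatlov, Jin and Nonnenmacher \cite{DJN}). We refer to Laurent \cite{Lau} for a survey. By contrast, the resolvent test of Burq and Zworski \cite{BZ} and Miller \cite{Mil} characterizes only the validity of \eqref{obs} for \emph{some} $\tau$. This leaves the following question, which to our knowledge has remained open:
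\begin{center}
\emph{If \eqref{sys} is exactly controllable in some time, is it exactly controllable in every time?}
\end{center}
Positive minimal times are known for other generators. Burq and Sun \cite{BS} found one for the Grushin operator, and Fermanian Kammerer and Letrouit \cite{FL} for sub-Laplacians on quotients of groups of Heisenberg type. They also occur for confining potentials on $\R^d$, see Prouff \cite{Pro}. In these examples either ellipticity or compactness fails.

We answer the question in the negative. Let $\T=\R/2\pi\Z$, write the points of $\T^d$ as $(x,z)\in\T^2\times\T^{d-2}$, and consider the analytic metrics
$$
g_\varepsilon={\rm d}x_1^2+{\rm d}x_2^2+({\rm d}z_1+\varepsilon\sin x_1\,{\rm d}x_2)^2+{\rm d}z_2^2+\dots+{\rm d}z_{d-2}^2 .
$$
They all have the same volume form, and $g_0$ is flat. Denote the corresponding optimal times by $\tau_\varepsilon^*$. In Section \ref{sec_ex} we deduce the following from our main theorem.

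\begin{proposition}\label{torus}
Let $d\ge3$ and $T_0>0$. There are open sets $\omega\subset\T^d$ of arbitrarily small measure such that, for every $\varepsilon\neq0$, the system \eqref{sys} on $(\T^d,g_\varepsilon)$ is exactly controllable in time $\tau$ if and only if $\tau>T_0$. Moreover, for any sequence of nonzero numbers $\varepsilon_j\to0$, there are $\psi\in X$ and $M>0$ such that $\tau_0^*(M,\psi)<T_0/2$ and $\tau^*_{\varepsilon_j}(M,\psi)>T_0$ for all $j$.
\end{proposition}

The mechanism is local, and it is best explained in a more general framework. Let $\alpha=\alpha_1{\rm d}x_1+\alpha_2{\rm d}x_2$ be a smooth real $1$-form on $\T^2$, and set
$$
B=\partial_1\alpha_2-\partial_2\alpha_1,\qquad
g^\alpha={\rm d}x_1^2+{\rm d}x_2^2+({\rm d}z_1+\alpha)^2+{\rm d}z_2^2+\dots+{\rm d}z_{d-2}^2 .
$$
For $p\in\R^2$ we write $p^\perp=(-p_2,p_1)$. Our assumptions are as follows.

\medskip
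\noindent(H1) We have $d\ge3$, and an open subset of the interior of $\M$ is isometric to $(D\times\T^{d-2},g^\alpha)$, with $D\subset\T^2$ open. The control region is $\omega=\M\setminus(K\times\T^{d-2})$, where $K$ is a compact subset of $D\cap\{B\ne0\}$.

\smallskip
\noindent(H2) For no $\beta\in\R$ does the equation $\ddot x=\beta B(x)\dot x^\perp$ have a nonconstant solution which stays in $K$ for all times.

\medskip
\noindent Note that $K\neq\T^2$, because $B$ has mean zero. On $\{B\ne0\}$ we define
$$
W=\frac{(\nabla B)^\perp}{B^2},\qquad Y=|B|\,W,
$$
and we call $Y$ the \emph{drift}. For $A\subset\{B\neq0\}$, let $\tK(A)\in[0,\infty]$ be the supremum of those $s\ge0$ for which $Y$ has an integral curve $\gamma:[0,s]\to A$, with $\tK(\emptyset)=0$. The interior of $K$ is denoted by $\mathring K$.

\begin{theorem}\label{main}
Assume (H1) and (H2).

\noindent 1. The system \eqref{sys} is exactly controllable in every time $\tau>\tK(K)$, and in no time $\tau\le\tK(\mathring K)$.

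\smallskip
\noindent Assume in addition that $\tK(K)=\tK(\mathring K)=T_0\in(0,\infty)$.

\noindent 2. For every $\psi$ in a dense $G_\delta$ subset of $X$, the map $M\mapsto\tau^*(M,\psi)$ is a decreasing homeomorphism from $(0,\infty)$ onto $(T_0,\infty)$. For such $\psi$, the problem $(TP)^M$ has a unique optimal control $u^*$, and $\|u^*(t)\|=M$ almost everywhere.

\noindent 3. Let $\gamma:[0,s]\to D\cap\{B\ne0\}$ be an integral curve of $Y$ which spends zero time on $\partial K$. Let $a(t)$ be the measure of $\{t'\in[0,t]\ |\ \gamma(t')\notin K\}$, and let $(\psi_n)$ be the wave packets attached to $\gamma$ by Proposition \ref{packet}. If $a(t)=1/M$ has a unique solution $t_M$, and $T_0<t_M<s$, then $\tau^*(M,\psi_n)\to t_M$.
\end{theorem}

The number $t_M$ is the optimal time of the limit problem, in which a unit mass travels along $\gamma$ and can be removed at rate $M$ while it is outside $K$.

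The duality scheme of Section \ref{sec_opt}, used for assertions 2 and 3, is borrowed from Tucsnak, Wang and Wu \cite{TWW}, who studied parabolic systems whose generators depend on a small parameter (see also B\'arcena-Petisco and Tucsnak \cite{BT}). They obtain the optimal time by inverting the minimal norm, and the minimal norm from the dual functional of Fabre, Puel and Zuazua \cite{FPZ}. They prove that this functional is coercive uniformly in the parameter by testing a normalized sequence of counterexamples against the limit system. Our observation is that a single Laplace--Beltrami operator can contain such a family. The $n$-th Fourier mode in $z_1$ evolves under a magnetic Laplacian with field $nB$, and the small parameter is $1/n$. Unlike in \cite{TWW}, the limit has a different type: it is a transport along $Y$ with speed at least $|Y|$.

The drift itself is the classical guiding center motion of a charged particle, see Northrop \cite{Nor}. Its quantum version was studied by Raymond and V\~u Ng\d{o}c \cite{RV} and by Boil and V\~u Ng\d{o}c \cite{BV}. It is related to the Reeb dynamics of sub-Laplacians \cite{CHT}. The idea that a zero point energy produces a finite speed, and hence a minimal time, is already in \cite{BS,FL}.

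The paper is organized as follows. Section \ref{sec_mag} collects estimates for magnetic Laplacians which are uniform in the field. In Section \ref{sec_drift} we approximate their dynamics by the drift. Section \ref{sec_opt} relates time and norm optimal controls. Theorem \ref{main} is proved in Section \ref{sec_proof}, and Section \ref{sec_ex} contains examples and open questions. Two auxiliary lemmas are proved in the Appendix.

\section{Some estimates for magnetic Laplacians}\label{sec_mag}

In this section and the next we assume (H1). For functions on $\T^2$ we denote by $\|\cdot\|$ the norm of $L^2(\T^2)$ and by $\|\cdot\|_A$ that of $L^2(A)$. Constants $C$ never depend on $n$ or on the energy $E$ introduced below. For $n\in\Z$ we set
$$
\Pi_j=-i\partial_j-n\alpha_j,\qquad \Pi=(\Pi_1,\Pi_2),\qquad H_n=\Pi_1^2+\Pi_2^2 .
$$
The operator $H_n$ is self-adjoint and nonnegative on $L^2(\T^2)$, with compact resolvent. We have $[\Pi_j,f]=-i\partial_jf$ for a function $f$, and $[\Pi_1,\Pi_2]=inB$. With the notation $\{P,Q\}=PQ+QP$, this gives
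\begin{equation}\label{comm}
i[H_n,f]=\sum_j\{\partial_jf,\Pi_j\},\qquad i[H_n,\Pi_1]=n\{B,\Pi_2\},\qquad i[H_n,\Pi_2]=-n\{B,\Pi_1\}.
\end{equation}

The volume form of $g^\alpha$ is the Lebesgue measure, and its Laplacian is $\sum_j(\partial_j-\alpha_j\partial_{z_1})^2+\Delta_z$. For $\eta\in X$ and $k\in\Z^{d-2}$, define
\begin{equation}\label{four}
v_k(t,x)=(2\pi)^{1-d/2}\,{\rm e}^{i|k|^2t}\int_{\T^{d-2}}(S_t\eta)(x,z)\,{\rm e}^{-ik\cdot z}\dd z\qquad(x\in D).
\end{equation}
Then $v_k\in C(\R;L^2(D))$ solves, with $n=k_1$ and in the sense of distributions,
\begin{equation}\label{loc}
\dot v+iH_nv=0\qquad\text{in }D.
\end{equation}
By Parseval's identity,
\begin{equation}\label{pars}
\sum_k\|v_k(t)\|_A^2=\|S_t\eta\|^2_{L^2(A\times\T^{d-2})}\qquad(A\subset D).
\end{equation}

For $E\ge1$, let $Z_{n,E}$ be the span of the eigenfunctions of $H_n$ with eigenvalues in $[E/2,2E]$. Thus $\frac E2\|w\|^2\le\|\Pi w\|^2\le2E\|w\|^2$ for $w\in Z_{n,E}$.

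\begin{lemma}\label{basic}
Let $\varrho\in C^\infty(\T^2;\R)$, $A=\supp\varrho$ and $w\in C^\infty(\T^2)$.

\noindent 1. We have $\|\varrho\,\Pi w\|^2\le C(\|H_nw\|_A+\|w\|_A)\|w\|_A$.

\noindent 2. If $A\subset\{B\ne0\}$, then
$\displaystyle |n|\int\varrho^2|w|^2\le\int\frac{\varrho^2}{|B|}|\Pi w|^2+C(\|\Pi w\|+\|w\|)\|w\|$.

\noindent 3. If $|n|\le C_0E$ and $w\in Z_{n,E}$, then $\|\Pi_j\Pi_kw\|\le CE\|w\|$, with $C$ depending on $C_0$.
\end{lemma}

\begin{proof}
The first assertion follows from
$\|\varrho\,\Pi w\|^2\le|\langle H_nw,\varrho^2w\rangle|+2\|\varrho\,\Pi w\|\,\|w\nabla\varrho\|$.

For the second, note that $0\le\|(\Pi_1\pm i\Pi_2)\phi\|^2=\|\Pi\phi\|^2\mp n\int B|\phi|^2$. Let $\phi=\varrho|B|^{-1/2}w$, and apply this separately to the parts of $\phi$ supported in $\{B>0\}$ and in $\{B<0\}$. We get $|n|\int\varrho^2|w|^2\le\|\Pi\phi\|^2$, and it remains to expand the right hand side.

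Finally, by \eqref{comm},
$$
\|\Pi\,\Pi_kw\|^2=\langle\Pi_kH_nw,\Pi_kw\rangle+\langle[H_n,\Pi_k]w,\Pi_kw\rangle\le C(E^2+|n|E)\|w\|^2.\qedhere
$$
\end{proof}

Spectral cutoffs are almost local, uniformly in $n$. For a real even function $G\in C_c^\infty(\R)$ and $m\ge2$, put $[G]_m=\|G^{(m)}\|_{L^1}+\|(\sigma^2G)^{(m)}\|_{L^1}$, where $\sigma$ is the variable of $G$.

\begin{lemma}\label{offdiag}
If $A,A'\subset\T^2$ are at distance at least $\delta>0$, then, in operator norm,
$$
\|1_AG(\sqrt{H_n})1_{A'}\|+\|1_AG(\sqrt{H_n})\Pi_j1_{A'}\|\le C_{\delta,m}[G]_m.
$$
\end{lemma}

\begin{proof}
The equation $\ddot w+H_nw=0$ propagates at speed at most one, whatever $n$. Since $G(\sqrt{H_n})=\frac1{2\pi}\int\widehat G(s)\cos(s\sqrt{H_n})\dd s$, the first norm is at most $\int_{|s|\ge\delta}|\widehat G|\le C\|G^{(m)}\|_{L^1}$.

The adjoint of the second operator is $1_{A'}\Pi_jG(\sqrt{H_n})1_A$. Apply Lemma \ref{basic}.1 with $\varrho=1$ on $A'$ and $\supp\varrho$ at distance at least $\delta/2$ from $A$. Then use the bound just proved for $G$ and for $\sigma^2G$.
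\end{proof}

\begin{corollary}\label{source}
Let $\Lambda\subset D$ be compact, and let $\chi\in C_c^\infty(D;[0,1])$ equal $1$ near $\Lambda$. If $v\in L^2((0,\tau)\times D)$ solves \eqref{loc}, then $w=G(\sqrt{H_n})(\chi v)$ is an $H^1$ function of time with values in a finite dimensional space of smooth functions, and
$$
\int_0^\tau\|\dot w+iH_nw\|_\Lambda^2\dd t\le C[G]_m^2\int_0^\tau\|v\|_D^2\dd t.
$$
\end{corollary}

\begin{proof}
We have $\dot w+iH_nw=G(\sqrt{H_n})\big(2\sum_j\Pi_j(v\,\partial_j\chi)+iv\,\Delta_x\chi\big)$. The derivatives of $\chi$ are supported away from $\Lambda$, so Lemma \ref{offdiag} applies.
\end{proof}

We fix even functions $\varphi_0,\varphi\in C_c^\infty(\R;[0,1])$, supported in $\{\sigma^2\le2\}$ and $\{1/2\le\sigma^2\le2\}$ respectively, such that $\varphi_0(\sigma)^2+\sum_{j\ge1}\varphi(2^{-j/2}\sigma)^2=1$. In particular $\varphi_0=1$ on $[-1,1]$. By scaling,
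\begin{equation}\label{scal}
[\varphi_0(\cdot/\sqrt E)]_5+[\varphi(\cdot/\sqrt E)]_5\le C/E\qquad(E\ge1).
\end{equation}

\section{Approximation of the dynamics by the drift}\label{sec_drift}

If $w\in H^1((0,\tau);Z_{n,E})$ and $F(t)$ is a smooth family of symmetric operators, then
\begin{equation}\label{heis}
\frac{\rm d}{{\rm d}t}\langle Fw,w\rangle=\langle(\dot F+i[H_n,F])w,w\rangle+2\re\langle Fw,\dot w+iH_nw\rangle .
\end{equation}
The next lemma corrects a test function $f$ so that \eqref{heis} becomes an approximate transport equation.

\begin{lemma}\label{drift}
Let $C_0>0$ and let $f\in C^\infty([0,\tau]\times\T^2;\R)$ be supported in $[0,\tau]\times\{B\ne0\}$. For $n\ge1$ there are symmetric differential operators $F(t)$, with smooth coefficients supported in $\supp f$, with the following property. If $1\le\sqrt E\le n\le C_0E$ and $w\in Z_{n,E}$, then
\begin{equation}\label{d1}
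\|(F-f)w\|\le C\frac{\sqrt E}n\|w\|,
\end{equation}
\begin{equation}\label{d2}
\Big|\langle(\dot F+i[H_n,F])w,w\rangle-\int\Big(\dot f\,|w|^2+\frac1n(W\cdot\nabla f)|\Pi w|^2\Big)\Big|
\le C\Big(\frac{\sqrt E}n+\frac{E^{3/2}}{n^2}\Big)\|w\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We write $\D_r$ for any finite sum of terms $c\,\Pi_{j_1}\cdots\Pi_{j_s}$ with $s\le r$, where the $c$ are smooth functions of $(t,x)$ independent of $n$. By Lemma \ref{basic}.3,
\begin{equation}\label{Dr}
\|\D_rw\|\le CE^{r/2}\|w\|\quad(r\le2),\qquad |\langle\D_3w,w\rangle|\le CE^{3/2}\|w\|^2 .
\end{equation}
For a real vector field $V$ and a real symmetric matrix field $P$, put
$$
L(V)=\frac12\sum_j\{V_j,\Pi_j\},\qquad Q(P)=\sum_{j,k}\Pi_jP_{jk}\Pi_k .
$$
By \eqref{comm} we have $i[H_n,f]=2L(\nabla f)$. For functions $b$ and $c$ we have the exact identity $\{c,\{b,\Pi_j\}\}=2\{bc,\Pi_j\}$. Hence
\begin{align*}
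i[H_n,L(V)]&=\frac12\sum_{j,k}\{\{\partial_kV_j,\Pi_k\},\Pi_j\}+\frac n2\big(\{V_1,\{B,\Pi_2\}\}-\{V_2,\{B,\Pi_1\}\}\big)\\
&=Q(P)+\D_1+2nL(BV^\perp),
\end{align*}
where $P_{jk}=\partial_jV_k+\partial_kV_j$. We choose $V=(\nabla f)^\perp/B$. Then $BV^\perp=-\nabla f$ and $\operatorname{div}V=W\cdot\nabla f$. Therefore
\begin{equation}\label{first}
i\Big[H_n,f+\frac1nL(V)\Big]=\frac1nQ\big((W\cdot\nabla f)\,{\rm Id}\big)+\frac1nQ(P^0)+\frac1n\D_1,
\end{equation}
where $P^0$ is the traceless part of $P$.

It remains to remove $Q(P^0)$. Let $J=\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$, so that $i[H_n,\Pi]=2nBJ\Pi+n\D_0$ by \eqref{comm}. A traceless symmetric matrix $R$ anticommutes with $J$, and $RJ$ is again traceless and symmetric. For a field of such matrices, the Leibniz rule gives
$$
i[H_n,Q(R)]=2nQ\big(B(J^{T}R+RJ)\big)+n\D_1+\D_3=4nQ(BRJ)+n\D_1+\D_3 .
$$
In this computation the $\Pi_j$ are commuted with functions only, never with each other. We take $R=P^0J/(4B)$, so that $4BRJ=-P^0$, and we set
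$$
F=f+\frac1nL(V)+\frac1{n^2}Q(R).
$$
By \eqref{first},
$$
i[H_n,F]=\frac1nQ\big((W\cdot\nabla f)\,{\rm Id}\big)+\frac1n\D_1+\frac1{n^2}\D_3 .
$$
Both $F-f$ and $\dot F-\dot f$ have the form $n^{-1}\D_1+n^{-2}\D_2$. Thus \eqref{d1} and \eqref{d2} follow from \eqref{Dr}.
\end{proof}

By Lemma \ref{basic}.2, the energy density $|\Pi w|^2/n$ in \eqref{d2} is essentially at least $|B||w|^2$. This is why the speed is at least $|Y|$. We now show that this speed is attained.

\begin{proposition}\label{packet}
Let $\gamma:[0,s]\to D\cap\{B\ne0\}$ be an integral curve of $Y$. There are unit vectors $\psi_n\in X$ such that, for every $r>0$,
$$
\|S_t\psi_n\|_{L^2(\{x\in D\,:\,|x-\gamma(t)|<r\}\times\T^{d-2})}\to1\qquad(n\to\infty),
$$
uniformly for $t\in[0,s]$.
\end{proposition}

\begin{proof}
Since $Y\cdot\nabla B=0$, the number $b=|B(\gamma(t))|$ is constant, and $\gamma$ is an integral curve of $bW$. Let $\Lambda\subset D\cap\{B\ne0\}$ be a compact neighborhood of the range of $\gamma$, and let $\chi$ be as in Corollary \ref{source}.

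Put $x'=x-\gamma(0)$ and $B_0=B(\gamma(0))$. There is a real polynomial $\Theta(x')$ of degree at most two such that $(\alpha_1,\alpha_2)-\nabla\Theta=\frac12B_0\,x'^\perp+O(|x'|^2)$. Let $\chi_0$ be a cutoff supported in a small disk inside $\Lambda$ and equal to $1$ near $\gamma(0)$. We set
$$
v_n^0=c_n\chi_0\,{\rm e}^{in\Theta}\,{\rm e}^{-nb|x'|^2/4},\qquad \psi_n=(2\pi)^{1-d/2}\,v_n^0(x)\,{\rm e}^{inz_1},
$$
where $c_n>0$ is such that $\|v_n^0\|=1$, and $\psi_n$ is extended by zero to $\M$. The Gaussian is an eigenfunction of $(-i\nabla-\frac n2B_0x'^\perp)^2$ with eigenvalue $nb$, and it is concentrated at the scale $|x'|\sim n^{-1/2}$. The remainder in the vector potential is $nO(|x'|^2)$, with divergence $nO(|x'|)$. Hence
\begin{equation}\label{quasi}
\|(H_n-nb)v_n^0\|\le C\sqrt n .
\end{equation}

Let $v_n$ be the coefficient \eqref{four} of $S_t\psi_n$ with $k=(n,0,\dots,0)$. Then $\chi v_n(0)=v_n^0$ and $\|v_n(t)\|_D\le1$. For large $n$, define
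$$
G_n(\sigma)=\varphi_0\big(n^{-1/4}(|\sigma|-\sqrt{nb})\big),\qquad w_n=G_n(\sqrt{H_n})(\chi v_n).
$$
We have $[G_n]_9\le C/n$, $\|w_n(t)\|\le1$, $w_n(t)\in Z_{n,nb}$ and $\|(H_n-nb)w_n(t)\|\le Cn^{3/4}$. Consequently, for any smooth function $c$,
\begin{equation}\label{equi}
\frac1n\int c\,|\Pi w_n|^2=\frac1n\langle H_nw_n,cw_n\rangle+O(n^{-1/2})=b\int c\,|w_n|^2+O(n^{-1/4})\qquad(c\text{ real}).
\end{equation}
Moreover $G_n(\sqrt\lambda)=1$ when $|\lambda-nb|\le\sqrt b\,n^{3/4}$. So \eqref{quasi} gives $\|w_n(0)-v_n^0\|\le Cn^{-1/4}$.

Let $f$ solve $\dot f+bW\cdot\nabla f=0$, with $0\le f(0,\cdot)\le1$ and $f(0,\gamma(0))=1$. We take the support of $f(0,\cdot)$ so small that $f(t,\cdot)$ is supported in $\Lambda\cap\{|x-\gamma(t)|\le r/2\}$ for all $t\in[0,s]$. Integrate \eqref{heis} over $(0,t)$, with $F$ given by Lemma \ref{drift} and $E=nb$. By \eqref{d1}, \eqref{d2}, \eqref{equi} and Corollary \ref{source},
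$$
\int f(t)|w_n(t)|^2=\int f(0)|w_n(0)|^2+O(n^{-1/4})\to1,
$$
uniformly in $t$. On the other hand, Lemma \ref{offdiag} and $|G_n|\le1$ give
$$
\|w_n(t)\|_{\supp f(t,\cdot)}\le\|v_n(t)\|_{D\cap\{|x-\gamma(t)|<r\}}+C/n .
$$
We conclude by \eqref{pars}.
\end{proof}

\section{On the relation between the minimal time and the minimal norm}\label{sec_opt}

In this section $\omega\subset\M$ is any nonempty open set. We adapt the duality scheme of \cite{TWW} to a point target and a unitary group. Bang-bang properties for such groups go back to Loh\'eac and Tucsnak \cite{LT}, whose uniqueness argument is recalled in the Appendix.

\begin{lemma}\label{uc}
Let $P$ be either $-\Delta$ on $\M$ or $H_n$ on $\T^2$. If ${\rm e}^{-itP}\eta$ vanishes on a fixed nonempty open set for all $t$ in a set of positive measure, then $\eta=0$.
\end{lemma}

It follows that
$$
p_\tau(\eta)=\int_0^\tau\|1_\omega S_t\eta\|\dd t
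$$
is a norm on $X$ for each $\tau>0$. Since $\|1_\omega S_t\eta\|\le\|\eta\|$, the inequality \eqref{obs} holds if and only if $p_\tau$ is equivalent to the norm of $X$.

A control steers $\psi$ to zero in time $\tau$ if and only if $\psi+\int_0^\tau S_{-t}1_\omega u(t)\dd t=0$. Let $N^*(\tau,\psi)\in[0,\infty]$ be the infimum of $\|u\|_{L^\infty((0,\tau);X)}$ over these controls. By the Hahn--Banach theorem,
\begin{equation}\label{dual}
N^*(\tau,\psi)=\sup_{\eta\ne0}\frac{|\langle\psi,\eta\rangle|}{p_\tau(\eta)},
\end{equation}
and the infimum is attained when it is finite. Thus
\begin{equation}\label{inv}
\tau^*(M,\psi)=\inf\{\tau>0\ |\ N^*(\tau,\psi)\le M\}.
\end{equation}

\begin{proposition}\label{NT}
Let $T_0>0$ and $\psi\neq0$, and assume that \eqref{obs} holds for all $\tau>T_0$.

\noindent 1. For $\tau>T_0$ there is a unique control of norm $N^*(\tau,\psi)$ steering $\psi$ to zero. It satisfies $\|u(t)\|=N^*(\tau,\psi)$ almost everywhere.

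\noindent 2. The map $\tau\mapsto N^*(\tau,\psi)$ is a decreasing homeomorphism from $(T_0,\infty)$ onto $(0,N^*(T_0,\psi))$.
\end{proposition}

\begin{proof}
For $\tau>T_0$ the functional
$$
J^\tau(\eta)=\frac12p_\tau(\eta)^2+\re\langle\psi,\eta\rangle
$$
is convex, continuous and coercive. It has a minimizer $\widehat\eta$, which is nonzero because $\psi\ne0$. By Lemma \ref{uc} we have $1_\omega S_t\widehat\eta\ne0$ for almost every $t$, so $J^\tau$ is G\^ateaux differentiable at $\widehat\eta$. The Euler--Lagrange equation says that
$$
\widehat u(t)=p_\tau(\widehat\eta)\,\frac{1_\omega S_t\widehat\eta}{\|1_\omega S_t\widehat\eta\|}
$$
steers $\psi$ to zero. If $u$ is any control doing so, then
$$
\int_0^\tau\re\langle u(t),1_\omega S_t\widehat\eta\rangle\dd t=-\re\langle\psi,\widehat\eta\rangle=p_\tau(\widehat\eta)^2 .
$$
Hence $\|u\|_{L^\infty}\ge p_\tau(\widehat\eta)$, with equality only if $u=\widehat u$. This proves the first assertion. It also shows that the supremum in \eqref{dual} is attained at $\widehat\eta$.

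Since $\tau\mapsto p_\tau(\eta)$ is strictly increasing for $\eta\ne0$, the attainment implies that $N^*(\cdot,\psi)$ is strictly decreasing on $(T_0,\infty)$. Its continuity follows from $|p_\tau(\eta)-p_{\tau'}(\eta)|\le|\tau-\tau'|\,\|\eta\|$ and the equivalence of norms. If $p_\tau\ge c\|\cdot\|$, then $p_{j\tau}\ge jc\|\cdot\|$ for every positive integer $j$, so $N^*(\tau,\psi)\to0$ at infinity. Finally, as $\tau$ decreases to $T_0$, each quotient in \eqref{dual} increases to its value at $T_0$. Hence $N^*(\tau,\psi)\to N^*(T_0,\psi)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}

We assume (H1) and (H2). Until the proof of the theorem itself, we fix $\tau>\tK(K)$ and set $I=(\tau/4,3\tau/4)$. We denote by $K_\delta$ the closed $\delta$-neighborhood of $K$, and we fix $\delta_0>0$ such that $\Lambda=K_{\delta_0}\subset D\cap\{B\ne0\}$. The coercivity of $J^\tau$ will come from the following estimate, whose constant does not depend on $n$.

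\begin{proposition}\label{unif}
There is $C>0$ such that, for all $n\in\Z$ and all solutions $v\in L^2((0,\tau)\times D)$ of \eqref{loc},
$$
\int_I\|v\|_K^2\dd t\le\frac14\int_0^\tau\|v\|_D^2\dd t+C\int_0^\tau\|v\|^2_{D\setminus K}\dd t .
$$
\end{proposition}

The proof rests on two lemmas. The first provides an escape function for the drift and is proved in the Appendix.

\begin{lemma}\label{escape}
If $T'>\tK(K)$ and $\kappa_1<1$, there is $\zeta\in C^\infty(\T^2)$ such that $0\le\zeta\le T'$ and $Y\cdot\nabla\zeta>\kappa_1$ on $K$.
\end{lemma}

\begin{lemma}\label{block}
There are $\delta\in(0,\delta_0]$ and $C_1\ge1$ such that, for all $n\in\Z$, $E\ge C_1$ and $w\in H^1((0,\tau);Z_{n,E})$,
$$
\int_I\|w\|^2\dd t\le\frac1{12}\int_0^\tau\|w\|^2\dd t+C_1\int_0^\tau\Big(\|w\|^2_{\T^2\setminus K_\delta}+\|\dot w+iH_nw\|_\Lambda^2\Big)\dd t .
$$
\end{lemma}

\begin{proof}
Suppose that this fails for $\delta=1/m$ and $C_1=m$, for all large $m$. Omitting the index $m$, we obtain a sequence $(n,E,w)$ with $E\to\infty$ and
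\begin{equation}\label{contr}
\int_0^\tau\|w\|^2\dd t=1,\qquad\int_I\|w\|^2\dd t>\frac1{12},\qquad\int_0^\tau\|\dot w+iH_nw\|_\Lambda^2\dd t\to0 .
\end{equation}
In addition, for every compact set $A$ disjoint from $K$,
\begin{equation}\label{out}
\int_0^\tau\|w\|_A^2\dd t\to0,\qquad\int_0^\tau\|\Pi w\|_A^2\dd t=o(E).
\end{equation}
The second relation follows from the first, applied on a neighborhood of $A$, and from Lemma \ref{basic}.1. Replacing $w(t)$ by $\overline{w(\tau-t)}$ changes $n$ into $-n$, so we may assume $n\ge0$. Along a subsequence, one of the following three cases occurs.

\smallskip
\emph{Case 1: $E/n\to0$.} Lemma \ref{basic}.2 gives $\int_0^\tau\|w\|_\Lambda^2\dd t\le CE/n\to0$. With \eqref{out}, this contradicts \eqref{contr}.

\smallskip
\emph{Case 2: $n\le C_0E$ for some $C_0$, and $\sqrt E/n\to0$.} Choose $T'\in(\tK(K),\tau)$. Then choose $t_0\in(0,\tau/4)$ and $\kappa_1$ such that
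$$
\kappa:=\frac{T'}{\tau-2t_0}<\kappa_1<1 .
$$
Let $\zeta$ be given by Lemma \ref{escape}. Let $\varrho\in C^\infty(\T^2;[0,1])$ equal $1$ near $K$ and be supported in $\Lambda\cap\{Y\cdot\nabla\zeta>\kappa_1\}$. Let $\theta\in C_c^\infty((0,\tau);[0,1])$ be nondecreasing on $(0,t_0)$, equal to $1$ on $[t_0,\tau-t_0]$, and nonincreasing on $(\tau-t_0,\tau)$. We use the test function
$$
f(t,x)=\theta(t)\varrho(x)^2\big(\zeta(x)-\kappa(t-t_0)\big).
$$
The last factor is nonnegative for $t\le t_0$ and nonpositive for $t\ge\tau-t_0$. Hence
$$
\dot f\ge-\kappa\theta\varrho^2,\qquad W\cdot\nabla f\ge\kappa_1\frac{\theta\varrho^2}{|B|}-C\,1_{\supp\nabla\varrho}.
$$
Integrate \eqref{heis} over $(0,\tau)$, with $F$ given by Lemma \ref{drift}. There are no boundary terms. Since $Fw$ is supported in $\Lambda$, the last term of \eqref{heis} contributes $o(1)$, by \eqref{d1} and \eqref{contr}. This is $o(E/n)$, and so is the error in \eqref{d2}. Using \eqref{out} on $\supp\nabla\varrho$, we find
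$$
\frac{\kappa_1}n\iint\frac{\theta\varrho^2}{|B|}|\Pi w|^2\le\kappa\iint\theta\varrho^2|w|^2+o(E/n).
$$
By Lemma \ref{basic}.2, the right hand side is at most $\frac\kappa n\iint\theta\varrho^2|B|^{-1}|\Pi w|^2+o(E/n)$. As $\kappa<\kappa_1$, it follows that $\int_I\|\varrho\,\Pi w\|^2\dd t=o(E)$. By \eqref{out} we then have $\int_I\|\Pi w\|^2\dd t=o(E)$. But \eqref{contr} implies $\int_I\|\Pi w\|^2\dd t\ge E/24$, a contradiction.

\smallskip
\emph{Case 3: $n/\sqrt E\to\beta\in[0,\infty)$.} Here we follow the usual argument of \cite{Leb}, with the semiclassical calculus of \cite[Chapters 4, 5 and 14]{Zw}. Put $h=E^{-1/2}$. Then $h^2H_n$ is a semiclassical operator whose principal symbol converges to $p(x,\xi)=|\xi-\beta\alpha(x)|^2$.

Fix $\theta\in C_c^\infty(0,\tau)$ with $\theta\ge1_I$. Along a subsequence, there is a nonnegative measure $\mu$ on $T^*\T^2$ such that
$$
\int_0^\tau\theta\,\langle{\rm Op}_h(c)w,w\rangle\dd t\to\int c\dd\mu\qquad(c\in C_c^\infty(T^*\T^2)).
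$$
Since $w(t)\in Z_{n,E}$, no mass escapes to infinity and $\mu$ is supported in $\{1/2\le p\le2\}$. By \eqref{contr} and \eqref{out}, $\mu$ is nonzero and supported in $\{x\in K\}$.

Let $c$ be real and supported above the interior of $\Lambda$. Let $\varrho$ be a real cutoff supported in $\Lambda$ and equal to $1$ near the projection of $\supp c$. Apply \eqref{heis} to $F=h\theta(t)\varrho\,{\rm Op}_h(c)\varrho$, with a symmetric quantization, and integrate in time. In the limit, the Poisson bracket of $p$ and $c$ has zero integral against $\mu$. In view of the support of $\mu$, this holds for all $c$, so $\mu$ is invariant under the Hamiltonian flow of $p$.

Thus $\supp\mu$ contains a complete trajectory of this flow. Its projection stays in $K$, has speed $|\dot x|=2\sqrt p>0$, and solves $\ddot x=-2\beta B(x)\dot x^\perp$. This contradicts (H2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif}]
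We normalize $\int_0^\tau\|v\|_D^2\dd t=1$ and write $\mathcal O(v)=\int_0^\tau\|v\|^2_{D\setminus K}\dd t$. Let $\chi$ be as in Corollary \ref{source}, and let $\delta$ and $C_1$ be given by Lemma \ref{block}. For $E_0\ge C_1$ to be chosen, set $E_j=2^jE_0$ and
$$
G_0=\varphi_0(\cdot/\sqrt{E_0}),\qquad G_j=\varphi(\cdot/\sqrt{E_j})\quad(j\ge1),\qquad w_j=G_j(\sqrt{H_n})(\chi v).
$$
Then $\sum_{j\ge0}\|w_j(t)\|^2=\|\chi v(t)\|^2$, and $w_j(t)\in Z_{n,E_j}$ for $j\ge1$.

Split $\chi v$ into $1_Kv$ and $1_{D\setminus K}\chi v$. By Lemma \ref{offdiag} and \eqref{scal},
$$
\|w_j\|_{\T^2\setminus K_\delta}\le\|G_j(\sqrt{H_n})(1_{D\setminus K}\chi v)\|+CE_j^{-1}\|v\|_D .
$$
Together with Corollary \ref{source}, this yields
\begin{equation}\label{sum}
\sum_{j\ge0}\int_0^\tau\Big(\|w_j\|^2_{\T^2\setminus K_\delta}+\|\dot w_j+iH_nw_j\|_\Lambda^2\Big)\dd t\le2\,\mathcal O(v)+C_2E_0^{-2},
\end{equation}
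with $C_2$ independent of $n$ and $E_0$. We fix $E_0$ such that $C_1C_2E_0^{-2}<1/12$. Summing the estimates of Lemma \ref{block}, we obtain
\begin{equation}\label{high}
\sum_{j\ge1}\int_I\|w_j\|^2\dd t\le\frac16+2C_1\mathcal O(v).
\end{equation}

We claim that, for some $C$ independent of $n$,
\begin{equation}\label{low}
\int_I\|w_0\|^2\dd t\le\frac1{12}+C\,\mathcal O(v).
\end{equation}
Otherwise there is a sequence $(n,v)$ with $\mathcal O(v)\to0$ and $\int_I\|w_0\|^2\dd t>1/12$.

Suppose first that $|n|\to\infty$ along a subsequence. Since $\|\Pi w_0\|^2\le2E_0\|w_0\|^2$, Lemma \ref{basic}.2 gives $\int_0^\tau\|w_0\|^2_{K_\delta}\dd t\to0$. By \eqref{sum} we get $\limsup\int_0^\tau\|w_0\|^2\dd t\le C_2E_0^{-2}<1/12$, which is impossible.

We may therefore assume that $n$ is constant and that $v$ converges weakly in $L^2((0,\tau)\times D)$. The limit solves \eqref{loc} and vanishes outside $K$. Its extension by zero solves the same equation on $\T^2$, so it equals ${\rm e}^{-itH_n}\eta$ for some $\eta\in L^2(\T^2)$. It vanishes on the nonempty open set $\T^2\setminus K$, hence everywhere by Lemma \ref{uc}. Now $w_0$ is bounded in $H^1(0,\tau)$, with values in a fixed finite dimensional space, and it tends weakly to zero. So it tends to zero strongly in $L^2((0,\tau)\times\T^2)$, again a contradiction.

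This proves \eqref{low}. Adding \eqref{high} and \eqref{low} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau>\tK(K)$ and $\eta\in X$. Apply Proposition \ref{unif} to each of the functions \eqref{four} and sum over $k$. By \eqref{pars} and the conservation of $\|S_t\eta\|$,
$$
\frac\tau2\|\eta\|^2=\int_I\|S_t\eta\|^2\dd t\le\frac\tau4\|\eta\|^2+(C+1)\int_0^\tau\|1_\omega S_t\eta\|^2\dd t,
$$
which is \eqref{obs}.

Now let $0<\tau\le\tK(\mathring K)$ and $0<s<\tau$. There is an integral curve $\gamma:[0,s]\to\mathring K$ of $Y$. The corresponding unit vectors of Proposition \ref{packet} satisfy
$$
\limsup_{n\to\infty}\int_0^\tau\|1_\omega S_t\psi_n\|^2\dd t\le\tau-s .
$$
As $s$ can be arbitrarily close to $\tau$, the inequality \eqref{obs} fails. This proves the first assertion.

For the second assertion, consider the sets $\{\psi\ |\ N^*(T_0,\psi)\le j\}$, with $j\in\mathbb N$. By \eqref{dual} they are closed, convex and symmetric. If one of them had an interior point, it would contain a ball around the origin. Then \eqref{dual} would give $\|\eta\|\le Cp_{T_0}(\eta)$ for all $\eta$, contrary to the first assertion. By Baire's theorem, $N^*(T_0,\psi)=\infty$ for all $\psi$ in a dense $G_\delta$ set.

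For such $\psi$ we have $N^*(\tau,\psi)=\infty$ when $\tau\le T_0$. By Proposition \ref{NT} and \eqref{inv}, the function $\tau^*(\cdot,\psi)$ is the inverse of $N^*(\cdot,\psi):(T_0,\infty)\to(0,\infty)$. The time optimal controls are therefore the norm optimal controls at time $\tau^*(M,\psi)$. Their uniqueness and the bang-bang property follow from Proposition \ref{NT}.

For the third assertion, let $\tau\in(T_0,s]$ be such that $a(\tau)>0$. We claim that
\begin{equation}\label{Nconv}
N^*(\tau,\psi_n)\to1/a(\tau).
\end{equation}
By Proposition \ref{packet}, $\|1_\omega S_t\psi_n\|$ tends to $0$ if $\gamma(t)\in\mathring K$ and to $1$ if $\gamma(t)\notin K$. Hence $p_\tau(\psi_n)\to a(\tau)$, and the choice $\eta=\psi_n$ in \eqref{dual} gives $\liminf N^*(\tau,\psi_n)\ge1/a(\tau)$.

Conversely, the control $u(t)=-a(\tau)^{-1}1_{\{\gamma(t)\notin K\}}S_t\psi_n$ has norm $1/a(\tau)$. It steers $\psi_n-e_n$ to zero, where
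$$
e_n=\frac1{a(\tau)}\int_{\{t\le\tau\,:\,\gamma(t)\notin K\}}S_{-t}(1-1_\omega)S_t\psi_n\dd t\to0\quad\text{in }X .
$$
Since $\tau>T_0$, we have $N^*(\tau,e_n)\le C\|e_n\|$. Thus $N^*(\tau,\psi_n)\le1/a(\tau)+o(1)$, and \eqref{Nconv} is proved.

If $\tau_-<t_M<\tau_+$ are close enough to $t_M$, then $0<a(\tau_-)<1/M<a(\tau_+)$. By \eqref{Nconv}, we have $N^*(\tau_-,\psi_n)>M>N^*(\tau_+,\psi_n)$ for large $n$. By \eqref{inv} and the monotonicity of $N^*$, this gives $\tau_-\le\tau^*(M,\psi_n)\le\tau_+$, which ends the proof.
\end{proof}

\section{Examples, comments and open questions}\label{sec_ex}

We give two applications of Theorem \ref{main}. The first is the family of metrics from the Introduction.

\begin{example}\label{ex1}
Let $\alpha=\varepsilon\sin x_1\,{\rm d}x_2$ with $\varepsilon\ne0$. Then
$$
B=\varepsilon\cos x_1,\qquad Y=(0,\pm\tan x_1),
$$
so the speed of the drift does not depend on $\varepsilon$. Let $r\in(0,\pi/4)$ be so small that $\ell=T_0\tan r<\pi$. Consider a rectangle
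$$
K=\Big[\frac{j\pi}2+r,\ \frac{(j+1)\pi}2-r\Big]\times[c,c+\ell]\qquad(j\in\Z,\ c\in\R).
$$
The minimum of $|Y|$ on $K$ is $\tan r$, and it is attained along a vertical side. Hence $\tK(K)=\tK(\mathring K)=T_0$.

We check (H2). Suppose that a nonconstant solution of $\ddot x=\beta B\dot x^\perp$ stays in $K$ for all times. Its speed $|\dot x|$ is a positive constant. We must have $\beta\ne0$, since straight lines leave $K$. Viewing $K$ as a subset of $\R^2$, we compute
$$
\frac{\rm d}{{\rm d}t}\Big(\beta x_2+\frac{\dot x_1}{B(x_1)}\Big)=-\frac{B'(x_1)}{B(x_1)^2}\,\dot x_1^2 .
$$
The quantity in parentheses is bounded, and $B'$ does not vanish on $K$. So $\dot x_1\in L^2(\R)$. As $\ddot x$ is bounded, $\dot x_1\to0$ when $t\to\infty$. Then $|\ddot x_1|=|\beta B\dot x_2|$ is bounded below by a positive constant for large $t$, which is incompatible with $\dot x_1\to0$.

\begin{proof}[Proof of Proposition \ref{torus}]
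Let $m$ be the largest integer with $m\ell<2\pi$. Take $D=\T^2$, and let $K$ be the union of the $4m$ rectangles above with $j\in\{0,1,2,3\}$ and $c\in\frac{2\pi}m\{0,\dots,m-1\}$. They are disjoint, so a curve contained in $K$ lies in one of them. Thus (H1) and (H2) hold, and $\tK(K)=\tK(\mathring K)=T_0$, for every $\varepsilon\ne0$. The first claim now follows from Theorem \ref{main}. The proportion of $\T^2$ occupied by $K$ is $(1-4r/\pi)\,m\ell/(2\pi)$, which tends to $1$ as $r\to0$. Hence the measure of $\omega$ can be made arbitrarily small.

For the second claim, choose $\psi$ in the intersection of the dense $G_\delta$ sets given by Theorem \ref{main} for the metrics $g_{\varepsilon_j}$. Then $\tau^*_{\varepsilon_j}(M,\psi)>T_0$ for all $j$ and $M$. On the flat torus, \eqref{obs} holds for every nonempty open set and every positive time \cite{AM}. So $N^*(T_0/4,\psi)$ is finite for $g_0$, and any larger $M$ will do.
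\end{proof}
\end{example}

The second example shows that the topology of $\M$ plays no role.

\begin{example}
Let $(\M,g)$ be any compact connected Riemannian manifold of dimension $d\ge3$, with or without boundary. Let $\mathcal B$ be a ball in its interior, and let $T_0>0$. \emph{There are a smooth metric equal to $g$ outside $\mathcal B$, and an open set $\omega$, for which \eqref{sys} is exactly controllable in time $\tau$ if and only if $\tau>T_0$.}

Indeed, let $K$ be one rectangle from Example \ref{ex1}, with $\varepsilon=1$. Let $D$ and $D'$ be open rectangles with $K\subset D$ and $\overline D\subset D'$. The torus $\T^{d-2}$ embeds in $\R^{d-1}$ as a two-sided hypersurface. Hence $\mathcal B$ contains an open set diffeomorphic to $D'\times\T^{d-2}$. By a partition of unity, we obtain a metric equal to $g^\alpha$ on $D\times\T^{d-2}$ and to $g$ outside $D'\times\T^{d-2}$. Theorem \ref{main} applies with $\omega=\M\setminus(K\times\T^{d-2})$.
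\end{example}

We close with some comments and questions. The coefficients of the Laplacians in Proposition \ref{torus} converge with all their derivatives as $\varepsilon\to0$, and yet the optimal times need not converge. So the stability proved in \cite{TWW} for parabolic systems and ball targets has no general counterpart for \eqref{sys} with a point target.

Our construction needs one direction for the closed geodesics and two more for the drift. We therefore leave the question of the Introduction open for surfaces. We also do not know the answer for the Euclidean Laplacian in a bounded domain.

Finally, (H2) was used only in Case 3 of Lemma \ref{block}. By analogy with \cite{BZ}, one may expect that sufficiently unstable trapped curves can be allowed without changing the minimal time. We have not proved this.

\section{Appendix}

We prove here the two auxiliary lemmas used above.

\begin{proof}[Proof of Lemma \ref{uc}]
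Let $U$ be the open set and let $\phi\in L^2$ vanish outside $U$. Since $P\ge0$, the function $t\mapsto\langle{\rm e}^{-itP}\eta,\phi\rangle$ is bounded and holomorphic in the lower half-plane, and continuous up to the real axis. It vanishes on a subset of $\R$ of positive measure, so it vanishes identically by the theorem of F. and M. Riesz. On $\R$ it equals the absolutely convergent sum $\sum_\lambda{\rm e}^{-it\lambda}\langle\eta_\lambda,\phi\rangle$, where the $\eta_\lambda$ are the projections of $\eta$ on the eigenspaces of $P$. Hence every $\eta_\lambda$ vanishes on $U$. A solution of a second order elliptic equation with smooth coefficients and real principal part, on a connected manifold, vanishes identically if it vanishes on an open set \cite{Aro}. Thus $\eta_\lambda=0$ for all $\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{escape}]
Let $\widetilde Y$ be a smooth vector field on $\T^2$ which equals $Y$ near $K$, and let $\Phi_s$ be its flow. Let $q\in C^\infty(\T^2)$ be nonnegative, with zero set exactly $K$. For $\lambda>0$, put
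$$
\Gamma(s,x)=\exp\Big(-\lambda\int_0^sq(\Phi_{-\sigma}x)\dd\sigma\Big),\qquad\zeta(x)=\int_0^{T'}\Gamma(s,x)\dd s .
$$
Then $\zeta$ is smooth and $0\le\zeta\le T'$. Since $\widetilde Y\cdot\nabla\Gamma=-\lambda q\Gamma-\partial_s\Gamma$, we have
$$
Y\cdot\nabla\zeta=1-\Gamma(T',\cdot)\qquad\text{on }K.
$$
Because $T'>\tK(K)$, no trajectory of duration $T'$ is contained in $K$. By compactness, there is $c>0$ such that $\int_0^{T'}q(\Phi_{-\sigma}x)\dd\sigma\ge c$ for all $x\in K$. It suffices to choose $\lambda$ with ${\rm e}^{-\lambda c}<1-\kappa_1$.
\end{proof}

\end{document}
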